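# The optimal exponent in the second selection lemma

Claude

*Autonomous unpublished manuscript*

**Abstract.** Among any $\alpha\binom n{d+1}$ simplices spanned by $n$ points in $\mathbb R^d$, some $\Omega_d(\alpha^{d+1}n^{d+1})$ have a common point. We prove this and show that the exponent $d+1$ is best possible in every dimension. The lower bound holds for all continuous maps, which answers two questions of Holmsen and Hubard. It also implies that $n$ points in $\mathbb R^d$ have $O_d(n^{d-1/d})$ halving hyperplanes, which improves the known bounds for every $d\ge4$. The proof uses a decomposition of complexes of tensors that resembles the vertex decomposition method of Engström and Norén.

## 1. Introduction

Let $F_d(n,t)$ be the largest integer $F$ with the following property: among any $t$ closed $d$-simplices spanned by $n$ points in general position in $\mathbb R^d$, some $F$ have a common point. Define $F_d^{\rm top}(n,t)$ in the same way for the images of the $d$-faces under a continuous map $K\to\mathbb R^d$, where $K$ is a simplicial complex with $n$ vertices and $t$ faces of dimension $d$. Clearly $F_d^{\rm top}\le F_d$.

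Write $t=\alpha\binom n{d+1}$. The *second selection lemma* of Bárány, Füredi and Lovász [BFL] and of Alon, Bárány, Füredi and Kleitman [ABFK] states that
$$F_d(n,t)=\Omega_d(\alpha^{s_d}n^{d+1})$$
for some exponent $s_d$. Determining the smallest such exponent is described in [Ru] as the central open question about this lemma. It has been open even in the plane.

### Previous results

* **General dimension.** The exponent $(4d+1)^{d+1}$ of [ABFK] was lowered to $(2d+2)^{d+1}$ by Blagojević, Matschke and Ziegler [BMZ]. The best known exponent for general $d$ is $(d^4+d)(d+1)+\delta$ for any $\delta>0$, due to Rubin [Ru].
* **The plane.** Eppstein [Ep] and Nivasch and Sharir [NS] proved $F_2(n,t)=\Omega\big(t^3/(n^6\log^2n)\big)$. Bukh, Matoušek and Nivasch [BMN] proved $F_2(n,t)=O\big(t^2/(n^3\log(n^3/t))\big)$ for $t\ge n^{2.5}\log n$. This placed the exponent between $2$ and $3$.
* **Continuous maps.** Gromov [Gr] proved $F_d^{\rm top}=\Omega_d(n^{d+1})$ for $\alpha=1$. Holmsen and Hubard [HH, Problem 9] ask whether $F_d^{\rm top}=\Omega_{d,\alpha}(n^{d+1})$ for every fixed $\alpha>0$. They prove this for $\alpha$ near $1$, for random complexes, and for a class of tame maps.
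* **Halving hyperplanes.** The best bounds are $O(n^{4-1/18})$ in $\mathbb R^4$, due to Sharir [Sh], and $O\big(n^{d-1/(d(d-1)^4+d(d-1))+\delta}\big)$ for $d\ge5$, due to Rubin [Ru].

### New results

We determine both functions up to a constant factor, for all values of the parameters.

**Theorem 1.** For all $d\ge1$, $n\ge d+1$ and $1\le t\le\binom n{d+1}$, both $F_d(n,t)$ and $F_d^{\rm top}(n,t)$ are
$$\Theta_d\left(1+\frac tn+\Big(\frac t{n^d}\Big)^{d+1}\right).$$
In particular, both are $\Theta_d(\alpha^{d+1}n^{d+1})$ for $\alpha\ge n^{-1/d}$, and the optimal exponent is $s_d=d+1$.

The lower bound comes from a stronger statement that does not involve the number of vertices. Let $K_i$ denote the set of $i$-dimensional faces of $K$.

**Theorem 2.** For each $d\ge1$ there is $c_d>0$ with the following property. Let $K$ be a finite simplicial complex with $K_d\neq\emptyset$, let $f:K\to\mathbb R^d$ be continuous, and put
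$$D=c_d\,|K_d|/|K_{d-1}|.$$
Then there is a point $x\in\mathbb R^d$ such that, for every set $S$ of at most $D$ vertices, at least $D^{d+1}$ faces $\sigma\in K_d$ satisfy $\sigma\cap S=\emptyset$ and $x\in f(\sigma)$.

**Corollary 3.** For $d\ge2$, a set of $n$ points in general position in $\mathbb R^d$ has $O_d(n^{d-1/d})$ halving hyperplanes. It has $O_d\big(n^{\lfloor d/2\rfloor}(k+1)^{\lceil d/2\rceil-1/d}\big)$ $k$-sets.

This improves the known bounds for all $d\ge4$. For example, it gives $O(n^{15/4})$ in $\mathbb R^4$. For $d=2,3$ better bounds are already known; see [Ru].

**Corollary 4.** Let $C_1,\dots,C_n\subseteq\mathbb R^N$ be convex sets, $n\ge d+1$, such that at least $\alpha\binom n{d+1}$ of the $(d+1)$-tuples intersect, where $\alpha>0$. For every continuous $f:\mathbb R^N\to\mathbb R^d$, some fiber of $f$ meets $\Omega_d(\alpha n)$ of the sets.

This is the overlap fractional Helly theorem conjectured in [HH, Problem 7].

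**Corollary 5.** Let $q\ge1$ be any integer. If $|K_d|\ge (d+1)c_d^{-1}q\,|K_{d-1}|>0$, then for every continuous map $K\to\mathbb R^d$ there are $q$ pairwise disjoint $d$-faces whose images have a common point.

### Method and credit

Our strategy resembles the one that Engström and Norén [EN] used for Tverberg partitions constrained by a graph. It has three steps.

1. Define a recursive decomposability property on the system of constraints itself.
2. Verify it in rounds, with a budget that is only linear in the maximum degree.
3. Deduce that the independence complex is highly connected, and from this an intersection theorem.

Here the constraints forbid the faces that cover a given point of $\mathbb R^d$. The obstacle is that a dense complex need not have any connectivity. We therefore carry out the decomposition in a complex of tensors, removing vertices in batches (Sections 2 and 3). A dimension count then maps this complex into $K$ (Section 4), and a fixed point argument finishes the proof (Section 5). The matching construction is in Section 6.

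Several ingredients have precedents. Repeated random halving is used as in Alon [Al]. The weights in Section 4 are stresses of the kind studied by Kalai, Nevo and Novik [KNN]. Lemma 7 is related to the extendability of generic product codes, studied by Kalachev and Panteleev [KP]. The heavy faces in Section 5 are a form of spread approximation [KZ].

## 2. Decomposing a family of constraints

Throughout, $r=d+1$ and
$$D_0=(2r)^6,\qquad A=13(1+D_0)^r.$$

Fix a finite set $V=V_1\sqcup\dots\sqcup V_r$. The vertices of $V_j$ have *color* $j$. In Sections 2–4, a *face* is a subset $\rho\subseteq V$, possibly empty, with at most one vertex of each color. Its set of colors is $\operatorname{col}\rho$. A *facet* is a face with $r$ vertices, and a *ridge* is a face with $r-1$ vertices. We write $\rho+v$ for $\rho\cup\{v\}$.

A *constraint family* $\mathcal B$ is a set of nonempty faces. For $S\subseteq V$, let $\mathcal B-S$ consist of the members of $\mathcal B$ disjoint from $S$.

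**Definition.** Let $\mathbf m=(m_1,\dots,m_r)$ be a vector of positive integers. A constraint family $\mathcal B$ is *$\mathbf m$-decomposable* if one of the following holds.

* **(D0)** For each $j$, at most $m_j$ vertices of color $j$ occur in members of $\mathcal B$.
* **(D1)** For some $j$ there are a partition $V_j=V'\sqcup V''$ and positive integers $m'+m''=m_j$ such that $\mathcal B-V''$ is decomposable with $m_j$ replaced by $m'$, and $\mathcal B-V'$ is decomposable with $m_j$ replaced by $m''$.

The case $V'=\{v\}$, $m'=1$ corresponds to the link–deletion step of [EN]. One branch keeps $v$ as the only vertex of its color, and the other deletes $v$. Such steps cost one unit of budget per vertex, which is too much for us, so we allow larger batches.

Call $\mathcal B$ *$(D_1,\dots,D_r)$-sparse*, where all $D_i\ge1$, if for every face $\rho$ (including $\emptyset$) and every $I$ with $\operatorname{col}\rho\subseteq I\subseteq[r]$,
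$$\deg_I(\rho):=\big|\{\beta\in\mathcal B:\ \beta\supseteq\rho,\ \operatorname{col}\beta=I\}\big|\ \le\prod_{i\in I\setminus\operatorname{col}\rho}D_i. \tag{1}$$
If all $D_i$ equal $D$, we say *$D$-sparse*. Condition (1) is automatic when $I=\operatorname{col}\rho$. Hence a union of $k$ families that are $D$-sparse is $kD$-sparse. Taking $\rho=\emptyset$ shows that a $D$-sparse family has at most $(1+D)^r$ members.

**Lemma 6.** If $\mathcal B$ is $D$-sparse and $m_j\ge AD$ for all $j$, then $\mathcal B$ is $\mathbf m$-decomposable.

*Proof.* Put $\varphi(E)=E/2+E^{2/3}$. For $E>D_0\ge64$ we have $\varphi(E)\le 3E/4$.

*One split.* Suppose a family $\mathcal C$ is $(D_1,\dots,D_r)$-sparse, with all $D_i\le E$ and $D_j=E>D_0$. We claim that there is a partition $V_j=V'\sqcup V''$ for which both $\mathcal C-V''$ and $\mathcal C-V'$ are sparse with $D_j$ replaced by $\varphi(E)$.

Only the pairs $(\rho,I)$ with $j\in I\setminus\operatorname{col}\rho$ and $\deg_I(\rho)>0$ need attention. There are at most $\sum_I2^{|I|}E^{|I|}\le(3E)^r$ of them. For such a pair and $v\in V_j$, put
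$$w_v=\deg_I(\rho+v)\Big/\prod_{i\in I\setminus\operatorname{col}(\rho+v)}D_i .$$
By (1), $0\le w_v\le1$ and $\sum_v w_v\le E$. Put each $v$ into $V'$ or $V''$ independently with probability $1/2$. By Hoeffding's inequality, the probability that one of the two parts has weight more than $\varphi(E)$ is at most
$$2\exp\Big(-2E^{4/3}\Big/\sum_v w_v^2\Big)\le 2\exp(-2E^{1/3}).$$
Write $E=y^6$, so that $y>2r\geq4$. Then
$$\ln\big(2(3E)^r\big)\le2r+3ry<4ry<2y^2=2E^{1/3}.$$
The union bound proves the claim.

*The rounds.* One round applies the claim to the colors $1,\dots,r$ in turn, in every branch. It replaces an $E$-sparse family by $2^r$ families that are $\varphi(E)$-sparse. At each split, divide the budget of the color concerned as evenly as possible.

Let $E_0=D$ and $E_{i+1}=\varphi(E_i)$. Let $s$ be the first index with $E_s\le D_0$. Then $E_i\ge64(4/3)^{s-1-i}$ for $i<s$, so
$$\sum_{i<s}2E_i^{-1/3}\le\frac12\sum_{l\ge0}(3/4)^{l/3}<6.$$
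If $s\ge1$, this gives
$$64<E_{s-1}=2^{1-s}D\prod_{i<s-1}\big(1+2E_i^{-1/3}\big)\le2^{1-s}e^6D.$$
Thus $2^s\le13D$, and this also holds if $s=0$.

It follows that $m_j\ge2^s(1+D_0)^r$. After $s$ rounds every budget is still at least $(1+D_0)^r$. Every remaining family is $D_0$-sparse, so it has at most $(1+D_0)^r$ members and satisfies (D0). ∎

## 3. Independence complexes of tensors

All vector spaces and homology groups are over $\mathbb R$. A property holds *generically* if it holds on a nonempty Zariski open subset of the parameter space. Finitely many generic properties can be satisfied simultaneously.

Let $X_1,\dots,X_r$ be vector spaces. Put $X_J=\bigotimes_{j\in J}X_j$, with $X_\emptyset=\mathbb R$. Suppose each $v\in V_j$ has a linear form $\ell_v\in X_j^*$. For a face $\rho$ with $\operatorname{col}\rho\subseteq J$, applying the forms $\ell_v$, $v\in\rho$, to the corresponding tensor factors gives a contraction
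$$\ell_\rho:X_J\to X_{J\setminus\operatorname{col}\rho}.$$
Contractions in different factors commute.

Suppose all members of $\mathcal B$ have their colors in $J$. A system of tensors $h_\beta\in X_{J\setminus\operatorname{col}\beta}$, indexed by $\beta\in\mathcal B$, is *compatible* if
$$\ell_{\gamma\setminus\beta}\,h_\beta=\ell_{\beta\setminus\gamma}\,h_\gamma\qquad\text{whenever }\beta,\gamma\in\mathcal B\text{ and }\beta\cup\gamma\text{ is a face.}\tag{2}$$

**Lemma 7.** Let $\mathcal B$ be $\mathbf m$-decomposable with all its colors in $J$, and let $\dim X_j=m_j$. For generic forms $(\ell_v)$, every compatible system is of the form $h_\beta=\ell_\beta h$ for some $h\in X_J$.

*Proof.* Let $R$ be the map $h\mapsto(\ell_\beta h)_\beta$. Let $R'$ send a system to the list of differences of the two sides of (2). Both are given by matrices whose entries are polynomials in the forms, and $R'R=0$. The conclusion is equivalent to
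$$\operatorname{rank}R+\operatorname{rank}R'\ge\sum_{\beta\in\mathcal B}\dim X_{J\setminus\operatorname{col}\beta}.$$
This is a Zariski open condition, so it suffices to find one good choice of forms. We use induction on the decomposition.

*Case (D0).* Give the occurring vertices of color $j$ distinct coordinate forms on $X_j=\mathbb R^{m_j}$. A tensor in $X_J$ is a function on the grid $\prod_{j\in J}[m_j]$, and $\ell_\beta$ is restriction to a subgrid. The subgrids of $\beta$ and $\gamma$ meet exactly when $\beta\cup\gamma$ is a face. In that case (2) says that $h_\beta$ and $h_\gamma$ agree on the intersection. Glue these functions and extend by zero.

*Case (D1).* If $j\notin J$, then $\mathcal B-V''=\mathcal B$ and the induction hypothesis applies directly. Otherwise write $X_j=X'\oplus X''$, with dimensions $m'$ and $m''$. Choose generic forms on $X'$ for $v\in V'$, on $X''$ for $v\in V''$, and on $X_i$ for the vertices of each other color $i$. By induction, the conclusion holds both for $\mathcal B-V''$ with $X'$ and for $\mathcal B-V'$ with $X''$. Extend each form of color $j$ by zero on the other summand.

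Let $(h_\beta)$ be compatible. Define two new systems as follows.

* If $j\notin\operatorname{col}\beta$, write $h_\beta=h'_\beta+h''_\beta$ according to $X_j=X'\oplus X''$.
* If $\beta$ meets $V'$, put $h'_\beta=h_\beta$.
* If $\beta$ meets $V''$, put $h''_\beta=h_\beta$.

The system $(h'_\beta)$ is compatible for $\mathcal B-V''$. Indeed, if neither $\beta$ nor $\gamma$ has a vertex of color $j$, take the $X'$-component of (2). If both have one, (2) is unchanged. If only $\beta$ has one, then $\ell_{\beta\setminus\gamma}h''_\gamma=0$, so (2) is again the required equation. Likewise $(h''_\beta)$ is compatible for $\mathcal B-V'$.

Let $h'$ and $h''$ be tensors inducing these two systems. The forms of $V'$ kill $h''$, and those of $V''$ kill $h'$. Hence $h=h'+h''$ induces $(h_\beta)$. ∎

Now fix an integer $m\ge1$. For each color $j$ let $U_j=\mathbb R^{m+1}$. Let $e_j$ be its last basis vector, $\varepsilon_j$ its last coordinate form, and $W_j=\ker\varepsilon_j$. Write the form of a vertex $v\in V_j$ as
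$$\ell_v=a_v+u_v\varepsilon_j,$$
where $a_v$ is a form in the first $m$ coordinates and $u_v\in\mathbb R$.

Define a chain complex $T$ in degrees $-1,\dots,d$ by
$$T_i=\bigoplus_{|J|=i+1}U_J,\qquad \partial g=\sum_{j\in J}(-1)^{|J\cap[j-1]|}\,\varepsilon_jg\quad(g\in U_J).$$
Here $\varepsilon_j:U_J\to U_{J\setminus\{j\}}$ is contraction. Since contractions commute, $\partial^2=0$. For a constraint family $\mathcal B$, put
$$\mathcal B_J=\{\beta\in\mathcal B:\operatorname{col}\beta\subseteq J\},\qquad U_J(\mathcal B)=\{g\in U_J:\ \ell_\beta g=0\text{ for all }\beta\in\mathcal B_J\}.$$
These subspaces form a subcomplex $T(\mathcal B)$, which contains $T_{-1}=\mathbb R$. Enlarging $\mathcal B$ shrinks $T(\mathcal B)$.

For comparison, suppose we took $U_j=\mathbb R^{V_j}$, with $\ell_v$ the coordinates and $\varepsilon_j$ their sum. Then $T(\mathcal B)$ would be the augmented chain complex of the usual independence complex, whose faces are those containing no member of $\mathcal B$. In our setting $m$ may be much smaller than $|V_j|$.

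**Proposition 8.** Let $D\ge1$ and $m\ge AD$. For generic $(a_v,u_v)_{v\in V}$, every $D$-sparse family $\mathcal B$ satisfies $H_i(T(\mathcal B))=0$ for $-1\le i\le d-1$.

*Proof.* For $s\in[r]$, put $X^s_j=W_j$ if $j\le s$, and $X^s_j=U_j$ if $j>s$. By Lemmas 6 and 7, the conclusion of Lemma 7 holds generically for the family $\mathcal B_J$, the spaces $X^s_j$, and the restrictions of the forms $\ell_v$ to these spaces. There are finitely many triples $(\mathcal B,J,s)$, so we may assume it holds for all of them.

*Lifting claim.* Let $J\supseteq[s]$, and let $z\in U_{J\setminus\{s\}}(\mathcal B)$ be killed by $\varepsilon_1,\dots,\varepsilon_{s-1}$. Then there is $y\in U_J(\mathcal B)$, also killed by $\varepsilon_1,\dots,\varepsilon_{s-1}$, with $\varepsilon_sy=z$.

To prove this, note that $z\in X^s_{J\setminus\{s\}}$. Let $y_0=z\otimes e_s$, with $e_s$ in the factor of color $s$. Put $h_\beta=\ell_\beta y_0$ for $\beta\in\mathcal B_J$. If $s\notin\operatorname{col}\beta$, then $h_\beta=0$. If $s\in\operatorname{col}\beta$, the factor $e_s$ has been contracted away. In both cases $h_\beta\in X^s_{J\setminus\operatorname{col}\beta}$. The system satisfies (2), because it consists of contractions of one tensor. So some $h\in X^s_J$ has $\ell_\beta h=h_\beta$ for all $\beta\in\mathcal B_J$. Since $\varepsilon_1,\dots,\varepsilon_s$ kill $h$, the tensor $y=y_0-h$ proves the claim.

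For $0\le s\le r$, let $T^{(s)}\subseteq T(\mathcal B)$ consist of the chains whose nonzero components have index set $J\supseteq[s]$ and are killed by $\varepsilon_1,\dots,\varepsilon_s$. These are subcomplexes. We have $T^{(0)}=T(\mathcal B)$, and $T^{(r)}$ is zero in degrees below $d$. So it suffices to show that each cycle $z\in T^{(s-1)}$ is homologous in $T(\mathcal B)$ to a cycle in $T^{(s)}$.

Apply the lifting claim to each component of $z$ whose index set omits $s$. Let $y\in T^{(s-1)}$ be the sum of the lifts. Then
$$z'=z-(-1)^{s-1}\partial y$$
is a cycle in $T^{(s-1)}$, and all its nonzero components $z'_J$ have $s\in J$. The component of $\partial z'=0$ with index set $J\setminus\{s\}$ is therefore $\pm\varepsilon_sz'_J$. Hence $z'\in T^{(s)}$. ∎

## 4. Mapping the tensors into a simplicial complex

For a simplicial complex $L$ of faces, let $L(\mathcal B)$ be the subcomplex of faces containing no member of $\mathcal B$. Let $\widetilde C(L)$ be the augmented chain complex, with each face oriented by increasing color.

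**Proposition 9.** Let $D\ge1$ and $m\ge AD$. Let $\mathcal H$ be a set of facets, let $\mathcal R$ be the set of ridges contained in them, and suppose $|\mathcal H|>m|\mathcal R|$. Then there are forms $(\ell_v)$ and a complex $L$, generated by a nonempty subset of $\mathcal H$, with the following properties.

* **(a)** $H_i(T(\mathcal B))=0$ for all $i\le d-1$ and all $D$-sparse $\mathcal B$.
* **(b)** If $\rho\in L$ and $j\notin\operatorname{col}\rho$, then $\rho+v\in L$ for more than $m$ vertices $v\in V_j$.
* **(c)** There is a chain map $\Psi:T\to\widetilde C(L)$ that is the identity in degree $-1$ and maps $T(\mathcal B)$ into $\widetilde C(L(\mathcal B))$ for every $\mathcal B$.

*Proof.* Choose $(a,u)$ in the open set given by Proposition 8, such that any $m$ or fewer of the forms $a_v$ of one color are linearly independent. Fix $a$. Then (a) holds for generic $u$.

Consider real weights $\omega(\sigma)$ on the facets, zero outside $\mathcal H$, subject to
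$$\sum_{v\in V_j}\omega(\tau+v)\,a_v=0\qquad\text{for every ridge }\tau\text{ with missing color }j.\tag{3}$$
There are $|\mathcal H|$ unknowns and at most $m|\mathcal R|$ nontrivial scalar equations, so a nonzero solution exists. Let $L$ be generated by its support.

By (3) and the choice of $a$, every ridge of $L$ lies in more than $m$ facets of $L$. Each $\rho\in L$ with $j\notin\operatorname{col}\rho$ lies in a ridge of $L$ with missing color $j$. This proves (b).

For any face $\rho$, put
$$\widehat\omega(\rho)=\sum_{\text{facets }\sigma\supseteq\rho}\omega(\sigma)\prod_{v\in\sigma\setminus\rho}u_v .$$
This vanishes when $\rho\notin L$. The number $\widehat\omega(\emptyset)$ is a nonzero polynomial in $u$. Choose $u$ so that (a) holds and $\widehat\omega(\emptyset)\ne0$, and rescale $\omega$ so that $\widehat\omega(\emptyset)=1$.

Let $j\notin\operatorname{col}\rho$. Multiply (3) by $\prod_{w\in\tau\setminus\rho}u_w$ and sum over the ridges $\tau\supseteq\rho$ with missing color $j$. This gives $\sum_{v\in V_j}\widehat\omega(\rho+v)a_v=0$. The definition of $\widehat\omega$ gives $\sum_{v\in V_j}\widehat\omega(\rho+v)u_v=\widehat\omega(\rho)$. Together,
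$$\sum_{v\in V_j}\widehat\omega(\rho+v)\,\ell_v=\widehat\omega(\rho)\,\varepsilon_j.\tag{4}$$

For $g\in U_J$ define
$$\Psi(g)=\sum_{\operatorname{col}\rho=J}\widehat\omega(\rho)\,(\ell_\rho g)\,[\rho].$$
Let $j\in J$ and $\operatorname{col}\rho=J\setminus\{j\}$. Up to the common sign $(-1)^{|J\cap[j-1]|}$, the coefficients of $[\rho]$ in $\partial\Psi g$ and in $\Psi\partial g$ are
$$\sum_{v\in V_j}\widehat\omega(\rho+v)\,\ell_v(\ell_\rho g)\qquad\text{and}\qquad\widehat\omega(\rho)\,\varepsilon_j(\ell_\rho g).$$
These are equal by (4), so $\Psi$ is a chain map. It is the identity in degree $-1$ because $\widehat\omega(\emptyset)=1$. Finally, if $g\in U_J(\mathcal B)$ and a face $\rho$ with $\operatorname{col}\rho=J$ contains a member of $\mathcal B$, then $\ell_\rho g=0$. This proves (c). ∎

## 5. Proof of Theorem 2

Put $c_d=1/(4r^2A)$ and $\lambda=|K_d|/|K_{d-1}|$, so that $D=c_d\lambda$. If $D<1$, then only $S=\emptyset$ is allowed, and any point in the image of a $d$-face works. Assume $D\ge1$.

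**Step 1: coloring.** Let
$$m=\lceil2rAD\rceil=\lceil\lambda/(2r)\rceil<\lambda/r.$$
Color the vertices of $K$ independently and uniformly with $r$ colors. Call a face of $K$ rainbow if its vertices have distinct colors. The number of rainbow $d$-faces minus $m$ times the number of rainbow $(d-1)$-faces has expectation
$$r!\,r^{-r}\big(|K_d|-mr|K_{d-1}|\big)>0.$$
Fix a coloring for which this difference is positive. Apply Proposition 9 to the rainbow $d$-faces, with sparsity parameter $2rD$. We obtain $L\subseteq K$ and $\Psi$, and property (a) holds for all $2rD$-sparse families.

**Step 2: the constraints of a point.** Suppose the theorem fails. Then for every $x\in\mathbb R^d$ there is a set $S_x$ of at most $D$ vertices such that
$$\mathcal H_x=\{\sigma\in L_d:\ \sigma\cap S_x=\emptyset,\ x\in f(\sigma)\}$$
has fewer than $D^r$ members.

Call a face $\rho$ *heavy* for $x$ if it lies in at least $D^{r-|\rho|}$ members of $\mathcal H_x$. The empty face is not heavy. Let $\mathcal M_x$ be the family of inclusion-minimal heavy faces.

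The family $\mathcal M_x$ is $D$-sparse. Indeed, suppose $I\supsetneq\operatorname{col}\rho$ and $\deg_I(\rho)>0$. Then $\rho$ is not heavy, by minimality. Each facet contains exactly one face with color set $I$, so
$$\deg_I(\rho)\,D^{r-|I|}\le|\{\sigma\in\mathcal H_x:\sigma\supseteq\rho\}|<D^{r-|\rho|}.$$
This gives (1). Consequently
$$\mathcal B^x=\mathcal M_x\cup\{\{v\}:v\in S_x\}$$
is $2D$-sparse.

We claim that $x\notin f(L(\mathcal B^x))$. Let $\rho\in L$ be disjoint from $S_x$, with $x\in f(\rho)$. Extend $\rho$ to a facet of $L$ by adding the missing colors in increasing order, avoiding $S_x$. By (b), there are at least $m-D\ge D$ choices at each step. All the resulting facets belong to $\mathcal H_x$. So $\rho$ is heavy and contains a member of $\mathcal M_x$, which proves the claim.

Thus
$$O_x=\mathbb R^d\setminus f(L(\mathcal B^x))$$
is an open neighborhood of $x$.

**Step 3: a chain map in the opposite direction.** Let $Q$ be a $d$-simplex containing $f(L)$. By the Lebesgue number lemma, $Q$ has a triangulation $P_0$ in which the closed star of each vertex $w$ lies in some $O_{x(w)}$. Let $P$ be the barycentric subdivision of $P_0$.

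A simplex $\tau$ of $P$ is a chain $G_0\subsetneq\dots\subsetneq G_i$ of nonempty simplices of $P_0$. Put
$$\mathcal B^\tau=\bigcup_{w\text{ a vertex of }G_0}\mathcal B^{x(w)}.$$
This family is $2rD$-sparse. If $\tau'$ is a nonempty face of $\tau$, then the smallest member of $\tau'$ contains $G_0$. Hence $\mathcal B^{\tau'}\supseteq\mathcal B^\tau$ and $T(\mathcal B^{\tau'})\subseteq T(\mathcal B^\tau)$.

We define a chain map $\Gamma:\widetilde C(P)\to T$ with $\Gamma(\tau)\in T(\mathcal B^\tau)$ by induction on dimension. In degree $-1$ it is the identity. For an oriented $i$-simplex $\tau$, the chain $\Gamma(\partial\tau)$ is a cycle of degree $i-1\le d-1$ in $T(\mathcal B^\tau)$. By (a), it is the boundary of a chain in $T(\mathcal B^\tau)$, which we take as $\Gamma(\tau)$. By (c),
$$\Psi\Gamma(\tau)\in\widetilde C(L(\mathcal B^\tau)).\tag{5}$$

**Step 4: the trace.** Let $g:L'\to P$ be a simplicial approximation to $f$, where $L'$ is an iterated barycentric subdivision of $L$. Thus, for every point $y$, the image $g(y)$ lies in the smallest closed simplex of $P$ containing $f(y)$. Let $\Phi:\widetilde C(L)\to\widetilde C(P)$ be the subdivision chain map followed by $g_\#$.

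The chain map $\theta=\Phi\Psi\Gamma$ preserves the augmentation, and $Q$ is contractible. The Hopf trace formula gives
$$\sum_{i=0}^d(-1)^i\operatorname{tr}\big(\theta\,|\,C_i(P)\big)=1.$$
So some nonempty simplex $\tau=(G_0\subsetneq\dots\subsetneq G_i)$ has a nonzero coefficient in $\theta(\tau)$. By (5), $\tau$ occurs in $\Phi(\rho)$ for some $\rho\in L(\mathcal B^\tau)$. Hence there is a point $y$ of $\rho$ with $g(y)$ in the relative interior of $\tau$.

The smallest simplex of $P$ containing $f(y)$ therefore has $\tau$ as a face. It lies in a simplex of $P_0$ containing $G_0$. For any vertex $w$ of $G_0$, the point $f(y)$ thus lies in the closed star of $w$, and so in $O_{x(w)}$. But $\rho\in L(\mathcal B^\tau)\subseteq L(\mathcal B^{x(w)})$, so $f(y)\notin O_{x(w)}$. This contradiction proves Theorem 2. ∎

## 6. Proof of Theorem 1

### Lower bound

Clearly $F_d^{\rm top}(n,t)\ge1$. The image of a vertex of maximum degree lies in the images of at least $t/n$ of the $d$-faces. Since $|K_{d-1}|\le n^d$, Theorem 2 with $S=\emptyset$ gives $F_d^{\rm top}(n,t)\ge(c_dt/n^d)^{d+1}$.

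### Upper bound

Let $N=\lfloor n/(2d+1)\rfloor$. If $N=0$, then $t=O_d(1)$. If $N\ge1$ and $t>N^r$, then $(t/n^d)^r=\Omega_d(n^r)$. In both cases the trivial bound $F_d(n,t)\le t$ suffices. So assume $1\le t\le N^r$, and put
$$w=\lceil t/N^d\rceil\le N.$$

**The points.** Identify $\mathbb R^d$ with the hyperplane $\sum x_i=1$ in $\mathbb R^r$. Let $\mathbf e_0,\dots,\mathbf e_d$ be the standard basis, with indices taken modulo $r$. For an integer $b$, define a point labelled $(i,b)$ by
$$p_i(b)=\frac{\mathbf e_i+2^b\,\mathbf e_{i+1}}{1+2^b}.$$
For $d=2$, these points lie on the three sides of a triangle. We restore general position at the end.

**The simplices.** Consider the simplices $\operatorname{conv}\{p_0(b_0),\dots,p_d(b_d)\}$ with
$$b_1,\dots,b_d\in[N],\qquad 0\le b_0+b_1+\dots+b_d<w.\tag{6}$$
There are $wN^d\ge t$ such tuples. Since $-dN\le b_0<N$, they use at most $(2d+1)N\le n$ labelled points.

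Add $1$ modulo $N$ to each of $b_1,\dots,b_d$, and adjust $b_0$ to keep the sum fixed. This operation partitions the tuples into orbits of size $N$. In one orbit, each $b_i$ with $i\ge1$ takes every value once. The entry $b_0$ changes by $-d$ modulo $N$ at each step, so it takes any value at most $d$ times.

Select $t$ tuples from $\lceil t/N\rceil$ orbits. Each labelled point is then a vertex of at most $d\lceil t/N\rceil$ selected simplices.

**Counting the simplices through a point.** Fix $x$ in the standard simplex. Whenever $x_i,x_{i+1}>0$, put $z_i=\log_2(x_{i+1}/x_i)$. Call the label $(i,b)$ *special* if $z_i$ is defined and $|b-z_i|\le1$. There are at most $3r$ special labels, so at most $3rd\lceil t/N\rceil$ selected simplices have a special vertex.

Now consider a selected simplex that contains $x$ and has no special vertex. There are $\mu_i\ge0$ with $x=\sum_i\mu_i(\mathbf e_i+2^{b_i}\mathbf e_{i+1})$, that is,
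$$x_i=\mu_i+2^{b_{i-1}}\mu_{i-1}.$$
Call an index $i$ with $x_i>0$ *forward* if $\mu_i\ge x_i/2$, and *backward* otherwise.

* If $i$ is forward, then $x_{i+1}\ge2^{b_i}\mu_i\ge2^{b_i}x_i/2$. So $x_{i+1}>0$ and $b_i\le z_i+1$. Since $(i,b_i)$ is not special, $b_i<z_i$.
* If $i+1$ is backward, then $2^{b_i}x_i\ge2^{b_i}\mu_i>x_{i+1}/2$. So $x_i>0$ and $b_i>z_i-1$. Since $(i,b_i)$ is not special, $b_i>z_i$.

It follows that a forward index is followed by a forward index, and a backward index is preceded by a backward index. Some coordinate of $x$ is positive, so either all indices are forward or all are backward. In particular, all $z_i$ are defined, and $\sum_iz_i=0$.

If all indices are forward, then $\sum_ib_i<0$, contrary to (6). So all are backward. The numbers $b_i-z_i$ are then positive and have sum less than $w$. Thus $z_i<b_i<z_i+w$ for every $i$, which leaves at most $w^r$ tuples.

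Altogether, $x$ lies in at most
$$\lceil t/N^d\rceil^{\,r}+3rd\lceil t/N\rceil=O_d\Big(1+\frac tn+\Big(\frac t{n^d}\Big)^{d+1}\Big)$$
selected simplices.

Finally, add unused points to reach $n$ labelled points, and perturb all of them into general position. By compactness, a subfamily of closed simplices with empty intersection still has empty intersection after a sufficiently small perturbation. So the bound is preserved. ∎

**Remark (open simplices).** For $n$ points in general position in $\mathbb R^d$, any point lies on the boundary of only $O_d(n^d)$ spanned simplices [Ma, Lemma 9.1.2]. Hence the estimate $\Theta_d(\alpha^{d+1}n^{d+1})$ also holds for open simplices whenever $\alpha\ge C_dn^{-1/(d+1)}$, for a suitable constant $C_d$.

## 7. Proofs of the corollaries

**Corollary 3.** We use the reduction of [BFL]. Let $n-d$ be even. A halving simplex is spanned by $d$ of the points and has $(n-d)/2$ points on each side of its hyperplane. Suppose there are $h$ of them. Lovász's lemma [Ma, §11.3] states that a line parallel to none of them meets the relative interiors of $O_d(n^{d-1})$ of them.

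Project along a generic direction to $\mathbb R^{d-1}$. By Theorem 1 in dimension $d-1$, some point lies in $\Omega_d\big((h/n^{d-1})^d\big)$ projected simplices. It lies in the interior of $O_d(n^{d-1})$ of them by Lovász's lemma, and on the boundary of $O_d(n^{d-1})$ of them by the remark above. Hence
$$(h/n^{d-1})^d=O_d(n^{d-1}),$$
which gives $h=O_d(n^{d-1/d})$.

By [AACS] (see also [Ma, Theorem 11.1.1]), a bound $O(n^{d-c})$ for halving simplices, with $c>0$, implies the bound $O\big(n^{\lfloor d/2\rfloor}(k+1)^{\lceil d/2\rceil-c}\big)$ for $k$-sets. Take $c=1/d$. ∎

**Corollary 4.** Let $K$ be the nerve of the family. As in [HH], map the barycenter of each nonempty face $\tau$ to a point of $\bigcap_{i\in\tau}C_i$, and extend affinely over the barycentric subdivision. Call this map $g$. A simplex $\tau_0\subsetneq\dots\subsetneq\tau_l$ of the subdivision is mapped into $\bigcap_{i\in\tau_0}C_i$, by convexity. Hence $g(\sigma)\subseteq\bigcup_{i\in\sigma}C_i$ for every face $\sigma$.

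Apply Theorem 2 to $f\circ g$ to obtain a point $x$. The set $S=\{i:x\in f(C_i)\}$ meets every $d$-face whose image contains $x$. Therefore
$$|S|>D\ge c_d\,\alpha\binom n{d+1}\Big/\binom nd=\Omega_d(\alpha n).\qquad∎$$

**Corollary 5.** Here $D\ge(d+1)q$. Take $x$ from Theorem 2 and choose the $q$ faces one at a time, each time letting $S$ be the union of the faces already chosen. ∎
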